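\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\SSS}{\mathcal S^A(S)}
\newcommand{\Sh}{\mathcal S_h}
\newcommand{\St}{\widetilde{\mathcal S}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\db}{/\kern -4pt/}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title[A localization theorem for the skein algebra]
{A localization theorem for the\\ Kauffman bracket skein algebra:\\ punctured surfaces}
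\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Beilinson-Bernstein theorem for the Kauffman bracket skein algebra of a punctured surface at a root of unity of odd order. Once the puncture invariants are fixed, the skein algebra is the algebra of sections of an Azumaya algebra, with no higher cohomology, on a symplectic resolution of the relative character variety. Suppose that the order is at least the absolute value of the Euler characteristic, and that the puncture invariants avoid an explicit finite list of hypersurfaces. Then the two algebras have the same derived category, and the skein algebra is a non-commutative crepant resolution of the character variety. The list is sharp when there are at least two punctures.
\end{abstract}

\maketitle

Bonahon and Wong \cite{BW1, BW2} proposed to describe the representations of the Kauffman bracket skein algebra by geometric data, and they built representations that realize such data. The present article takes this program from individual irreducible representations to the category of all representations, in the case of punctured surfaces.

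Let $S$ be a connected oriented surface of genus $g$ with $s\geq 1$ punctures, and assume that
$$
n=-\chi(S)=2g-2+s\geq 2.
$$
The \emph{skein algebra} $\SSS$ is spanned by the framed links in $S\times[0,1]$, modulo the Kauffman relations $[K_1]=A^{-1}[K_0]+A[K_\infty]$ and $[K\cup O]=-(A^2+A^{-2})[K]$. Links are multiplied by stacking. Throughout, $q=A^2$ is a primitive $N$--th root of unity with $N\geq3$ odd.

Let $X=\mathrm{Hom}(\pi_1(S),\SL(\C))\db\SL(\C)$ be the character variety, which has dimension $3n$. Threading the Chebyshev polynomial $T_N$ along links embeds $\C[X]$ in the center of $\SSS$ \cite{BW1}. When $A^N=+1$ this embedding requires a spin structure, and we fix one that extends over the punctures. Let $P_k$ be a small loop around the $k$--th puncture. Let $X^\circ\subset X$ consist of the irreducible characters $r$ for which no $r(P_k)$ is $\pm\mathrm{Id}$.

\begin{thm}[\cite{BW1, FKL1, FKL2, FKL3}]
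\label{thm:Known}
The center of $\SSS$ is generated by $\C[X]$ and by the $[P_k]$, which satisfy $T_N([P_k])=-\Tr\,r(P_k)$. Above $X^\circ$, the algebra $\SSS$ is an Azumaya algebra of degree $N^{3g-3+s}$ over its center.
\end{thm}

For $h\in T=(\C^*)^s$, we fix the puncture invariants by considering
$$
\Sh=\SSS\big/\bigl([P_k]+h_k+h_k^{-1}\bigr)_{1\leq k\leq s}.
$$
This algebra lies over the \emph{relative character variety} $X_h\subset X$ defined by $\Tr\,r(P_k)=h_k^N+h_k^{-N}$. The variety $X_h$ is irreducible and normal, of dimension $d=3n-s$ \cite{FKL3, Wh}.

Theorem~\ref{thm:Known} describes the $\Sh$--modules supported in $X^\circ$. It says nothing about the singular points of $X_h$, such as the trivial character, which is the classical shadow of the Witten-Reshetikhin-Turaev representations. The construction of \cite{BW2} suggests what is missing. Its input is a pleated surface, which determines an eigenline at each puncture in addition to a character.

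Accordingly, define an \emph{enhanced character} to be the conjugacy class of a homomorphism $r\colon\pi_1(S)\to\SL(\C)$ together with lines $\ell_1,\dots,\ell_s\subset\C^2$, such that $r(P_k)$ preserves $\ell_k$ and such that $\ell_1$ is not invariant under $r(\pi_1(S))$. Let $Y_h$ be the space of enhanced characters for which $r(P_k)$ acts on $\ell_k$ by $h_k^N$. The projection $\pi\colon Y_h\to X_h$ is a symplectic resolution of singularities, and is an isomorphism above $X^\circ$.

\begin{thm}
\label{thm:Azumaya}
For every $h\in T$, there is a sheaf of Azumaya algebras $\cA_h$ of degree $N^{3g-3+s}$ on $Y_h$, equal to $\Sh$ above $X^\circ$, such that
$$
H^0(Y_h,\cA_h)=\Sh\qquad\text{and}\qquad H^i(Y_h,\cA_h)=0\ \text{ for }i>0.
$$
\end{thm}

In particular every $y\in Y_h$ provides a representation $E_y$ of $\Sh$ of dimension $N^{3g-3+s}$, namely the simple module of the fiber of $\cA_h$ at $y$. No ideal triangulation has to be realized.

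Say that $h$ is \emph{regular} if $h_k\neq\pm1$ for every $k$, and if
$$
h_1^{\pm1}h_2^{\pm1}\cdots h_s^{\pm1}\notin\{q^{n-2},q^{n-4},\dots,q^{2-n}\}
$$
for every choice of signs. The following is our main result.

\begin{thm}
\label{thm:Localization}
Suppose that $N\geq n$. If $h$ is regular, the algebra $\Sh$ has finite global dimension, and
$$
\RG\colon D^b\bigl(\mathrm{coh}(Y_h,\cA_h)\bigr)\to D^b(\Sh\text{\upshape --mod})
$$
is an equivalence between the derived categories of coherent $\cA_h$--modules and of finitely generated $\Sh$--modules. If $s\geq2$ and $h$ is not regular, then $\Sh$ has infinite global dimension and $\RG$ is not an equivalence.
\end{thm}

\begin{cor}
\label{cor:Consequences}
Suppose that $N\geq n$ and that $h$ is regular.
\begin{enumerate}
\item The algebra $\Sh$ is a twisted non-commutative crepant resolution of $X_h$ in the sense of \cite{SV}: it is Cohen-Macaulay, Azumaya in codimension~$1$, and of finite global dimension. When $N>s+2^{s-1}(n-1)$, every relative character variety of $S$ is resolved by some $\Sh$.
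\item If $h'$ is regular and $h_k'^N=h_k^N$ for every $k$, then $\Sh$ and $\mathcal S_{h'}$ are derived equivalent.
\item The space $\mathrm{Ext}^i_{\Sh}(E_y,E_{y'})$ is zero for $y\neq y'$, and is $\Lambda^iT_yY_h$ for $y=y'$. In particular the $E_y$ are indecomposable and pairwise non-isomorphic.
\item The number of irreducible representations of $\Sh$ with classical shadow $r$ is the rank of the Grothendieck group of coherent $\cA_h$--modules on $\pi^{-1}(r)$.
\end{enumerate}
\end{cor}

We do not treat closed surfaces or roots of unity $q$ of even order. For $s=1$, we do not decide whether regularity is also necessary.

The sheaf $\cA_h$ is built from Muller's skein algebra, in which arcs may end at the punctures. This algebra is Cohen-Macaulay, by a toric degeneration to the weight systems of a train track. Together with the geometry of $\pi$, this gives Theorem~\ref{thm:Azumaya}. For Theorem~\ref{thm:Localization} we shift the puncture invariants, using skeins with one free endpoint. The obstruction to each shift is computed in the Appendix, by an elementary argument which holds for all $A$.

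Theorem~\ref{thm:Localization} is modeled on the theorem of Bezrukavnikov-Mirkovi\'c-Rumynin \cite{BMR} for Lie algebras in positive characteristic, and on its analogue \cite{BaK} for quantum groups. The device of tensoring with the standard representation comes from Beilinson-Bernstein \cite{BB}. Similar hypersurfaces occur for quantum Hamiltonian reductions in \cite{MN}. Eigenlines at the punctures are central to \cite{FG}, and are quantized in \cite{JLSS}. Ganev-Jordan-Safronov \cite{GJS} obtained Azumaya algebras on the smooth loci of character varieties of closed surfaces and of multiplicative quiver varieties. See \cite{FKL3, KK, Yu} for further results on Azumaya loci, and \cite{Ob} for the double affine Hecke algebra of the four-puncture sphere.

Until \S\ref{sect:Minus}, we assume that $A^N=+1$.

\section{The Muller algebra and the Chebyshev-Frobenius homomorphism}

\subsection{The Muller algebra}

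Let $\Sigma$ be the compact surface with interior $S$, and choose a point $x_k$ on its $k$--th boundary circle. The \emph{Muller algebra} $\cM^A$ \cite{Mu} is spanned by the framed tangles in $\Sigma\times[0,1]$ whose endpoints lie on the \emph{markings} $x_k\times(0,1)$. One imposes the Kauffman relations, and sets to $0$ every tangle that contains a trivial arc. The simple diagrams, with no crossing and no trivial component, form a basis.

Exchanging the heights of two consecutive endpoints multiplies a tangle by $A^{\pm1}$. Thus disjoint arcs commute up to a power of $A$. The arc $b_k$ that goes from $x_k$ to itself along the boundary is central, because its two ends contribute opposite powers. Set
$$
\cR^A=\cM^A/(b_1,\dots,b_s).
$$
Counting endpoints on each marking grades $\cM^A$ and $\cR^A$ by the lattice $L=\{\mu\in\Z^s;\ \sum\mu_k\text{ even}\}$. The part of degree $0$ is $\SSS$. We write $e_1,\dots,e_s$ for the standard basis of $\Z^s$.

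For $A=1$, the spin structure identifies $\cM^1$ with the algebra of $\SL(\C)$--invariant polynomial functions of $(r,v_1,\dots,v_s)\in\mathrm{Hom}(\pi_1(S),\SL(\C))\times(\C^2)^s$; see \cite{CL, LY}. Up to sign, a closed curve is a trace, and an arc from $x_j$ to $x_k$ is the determinant of $v_j$ and of the transport of $v_k$ along the arc. In particular $b_k=0$ when $v_k$ is an eigenvector of $r(P_k)$.

\begin{thm}[\cite{LP, BL}]
\label{thm:Frobenius}
There is an algebra homomorphism $\Phi\colon\cM^1\to\cM^A$ which sends each simple closed curve $K$ to $T_N(K)$ and each simple arc $c$ to $c^N$. Its image is transparent: in the skein module of a marked $3$--manifold, a tangle threaded in this way can be isotoped across any other tangle. In particular the image of $\Phi$ is central. \qed
\end{thm}

\subsection{The Cohen-Macaulay property}

\begin{prop}
\label{prop:CM}
Through $\Phi$, the algebra $\cM^A$ is a finitely generated maximal Cohen-Macaulay module of rank $N^{3n+2s}$ over $\cM^1$. Similarly, $\SSS$ is a finitely generated maximal Cohen-Macaulay module of rank $N^{3n}$ over $\C[X]$.
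\end{prop}

\begin{proof}
Triangulate $\Sigma$ with exactly one vertex on each boundary circle, distinct from $x_k$, and no other vertex. There are $3n+2s$ edges. Spread the endpoints of diagrams along the boundary edges. Intersection numbers with the edges then identify the simple diagrams with the non-negative integer weight systems of the dual train track. These form the monoid $\Lambda$ of points of a lattice $\Lambda'\cong\Z^{3n+2s}$ that lie in a rational cone of full dimension.

Filter $\cM^A$ by total intersection number. When two diagrams in normal position are multiplied, exactly one resolution does not lower this number (see \cite{LY}). The associated graded algebra therefore has a basis $(x_m)_{m\in\Lambda}$ in which $x_mx_{m'}$ is a non-zero multiple of $x_{m+m'}$. The leading term of $\Phi(x_m)$ is a non-zero multiple of $x_{Nm}$.

Consequently $\mathrm{gr}\,\cM^A$ is a torsion-free $\Lambda'$--graded module over $\mathrm{gr}\,\Phi(\cM^1)\cong\C[N\Lambda]$, with a line in each degree $m\in\Lambda$. Each coset of $N\Lambda'$ contributes a graded summand of rank $1$, which is determined by its set of degrees. So this module is isomorphic to $\C[\Lambda]$. It is finitely generated of rank $N^{3n+2s}$, and Cohen-Macaulay by Hochster's theorem \cite{Ho}. Lift a homogeneous system of parameters of $\C[N\Lambda]$ to $\cM^1$. Then $\cM^A$ and $\cM^1$ are free over the resulting polynomial ring, with the same ranks as their graded versions. This proves the first statement.

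For the second, replace $\Lambda$ by its face of rank $3n$ where the boundary weights vanish.
\end{proof}

\section{Enhanced characters}

Let $Y'$ be the space of all enhanced characters, and let $t\colon Y'\to T$ record the eigenvalue $t_k$ of $r(P_k)$ on $\ell_k$. Let
$$
Y=\{(y,h)\in Y'\times T;\ h_k^N=t_k(y)\text{ for every }k\}.
$$
This is an \'etale covering of $Y'$, and $Y_h$ is the fiber of $Y\to T$. We write $\pi$ for each of the projections to $X$, and $Y^\circ=\pi^{-1}(X^\circ)\subset Y$.

Fix disjoint simple arcs $c_0,\dots,c_n$ from $x_1$ to itself whose loops generate $\pi_1(S)$. Consider the products $z=c\,a_2\cdots a_s\in\cR^1$, where $c$ is one of the $c_i$ and $a_k$ is a simple arc from $x_1$ to $x_k$. The degrees of the factors of $z$ form a basis of $L$, and $z$ has degree $\theta=(s+1,1,\dots,1)$.

\begin{lem}
\label{lem:Charts}
The space $Y'$ is a variety, projective over $X$, covered by the affine open sets $U_z=\Spec\cR^1[z^{-1}]_0$. The map $t$ is smooth, and its fibers are symplectic of dimension $d$. Along $\{z\neq0,\ b_1=\dots=b_s=0\}$, the variety $\Spec\cM^1$ is smooth and the $b_k$ have independent differentials.
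\end{lem}

\begin{proof}
At a point of $\Spec\cR^1$ where $z\neq0$, the lines $\ell_k=\C v_k$ define an enhanced character. Conversely, if $\ell_1$ is not invariant, some $c=c_i$ is non-zero. Join $x_k$ to an interior point of $c$ by a simple path that otherwise avoids $c$, and continue along $c$ in either direction. The two resulting arcs cannot both vanish, since the lines at the two ends of $c$ are distinct. So some $z$ is non-zero.

A diagram of degree $m\theta$ with $m>0$ has an endpoint on each marking, and contains an arc from $x_1$ to itself. It therefore vanishes if some $v_k=0$ or if $\ell_1$ is invariant. Hence $Y'=\mathrm{Proj}\bigoplus_m\cR^1_{m\theta}$.

The group $\SL(\C)$ acts freely where $z\neq0$, so $\Spec\cM^1$ is smooth there. An element fixing an enhanced character preserves $\ell_1$ and a translate $r(\gamma)\ell_1\neq\ell_1$, and commutes with $r(\gamma)$. It is therefore $\pm\mathrm{Id}$. The remaining statements are the standard properties of the quasi-Hamiltonian description of these moduli spaces at points with central stabilizer \cite{Boa, Yam}: with the $t_k$ fixed, the relation of $\pi_1(S)$ cuts out the space transversely, and the quotient is symplectic.
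\end{proof}

We write $\cO(\mu)$ for the line bundle on $Y'$ defined by $\mu\in L$. The bundle $\cO(\theta)$ is ample.

\begin{lem}
\label{lem:Strata}
The set $X_h-X^\circ$ is empty for $h$ outside of a hypersurface of $T$. In general it is a finite union of pieces $Z$, with integers $f_Z\geq1$ such that $\dim Z+2f_Z\leq d$ and such that the fibers of $Y_h\to X_h$ above $Z$ have dimension at most $f_Z$.
\end{lem}

\begin{proof}
A point outside of $X^\circ$ forces some $t_k=\pm1$ or some $\prod t_k^{\pm1}=1$. This gives the first statement.

The irreducible characters for which exactly $j\geq1$ of the $r(P_k)$ are central form a set of dimension $d-2j$, if there are any. The fibers above them are $(\PP^1)^j$.

The reducible characters form a set of dimension at most $2g$. Consider an enhanced character above one of them. Choose an invariant line $\ell$, on which $\pi_1(S)$ acts by a character $\psi$, and let $J=\{k;\ \ell_k\neq\ell\}$. Then $1\in J$. The complement $\PP^1-\{\ell\}$ defines a flat bundle of affine lines with linear part $\psi^2$, and the $\ell_k$ are flat sections over the union $\partial_J$ of the boundary circles indexed by $J$. Such data is classified by $H^1(\Sigma,\partial_J;\C_{\psi^2})$. The class is non-zero because $\ell_1$ is not invariant, and proportional classes give the same enhanced character.

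This cohomology group has dimension $n$, unless $H^2(\Sigma,\partial_J;\C_{\psi^2})\neq0$. The exception occurs only when $\psi^2=1$ and $\partial_J=\partial\Sigma$, and the dimension is then $n+1$. It cannot occur for $g=0$, since $r$ would be central and $\ell_1$ invariant. So the fibers have dimension at most $n-1$, except above finitely many characters when $g\geq1$, where they have dimension at most $n$. We conclude because $d=2g+2(n-1)$.
\end{proof}

\begin{prop}
\label{prop:Small}
The varieties $Y$ and $Y_h$ are smooth and irreducible, $Y^\circ=X^\circ\times_{\C^s}T$, and $Y-Y^\circ$ has codimension at least $2$. If the closure of a scheme point $x\in X-X^\circ$ has codimension $e$, and if $\pi^{-1}(x)\subset Y$ has dimension $f$, then $e\geq\max(2f+1,3)$.
\end{prop}

\begin{proof}
Above $X^\circ$, each $\ell_k$ is determined by its eigenvalue, and the map $X^\circ\to\C^s$ given by the traces of the $P_k$ is smooth. This identifies $Y^\circ$. By Lemma~\ref{lem:Strata}, $Y_h-Y^\circ$ has dimension less than $d$. As $Y_h$ is smooth of pure dimension $d$ and $X_h$ is irreducible, $Y_h$ is irreducible, and so is $Y$. The pieces $Z$ occur only above a hypersurface of $T$, so that all codimensions increase by $1$ when $h$ varies.
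\end{proof}

\section{The Azumaya algebra}

\subsection{Sheaves of skeins}

For $\mu\in L$, let $\cA_\mu$ be the sheaf on $Y'$ defined by
$$
\cA_\mu(U_z)=\cR^A\bigl[\Phi(z)^{-1}\bigr]_\mu .
$$
Then $\cA=\cA_0$ is a sheaf of $\cO_{Y'}$--algebras, and $\cA_{\mu+N\nu}=\cA_\mu\otimes\cO(\nu)$. An arc is invertible wherever the corresponding function of $\cR^1$ is non-zero, because $c^N=\Phi(c)$. On $U_z$ there are consequently invertible elements of every degree, and $\cA_\mu$ is an invertible $\cA$--bimodule.

\begin{lem}
\label{lem:LocallyFree}
The sheaf $\cA$ is locally free of rank $N^{3n}$ over $\cO_{Y'}$.
\end{lem}

\begin{proof}
Work near a point where $z\neq0$ and all $b_k=0$. By Proposition~\ref{prop:CM} and Lemma~\ref{lem:Charts}, the module $\cM^A$ is locally free there, and the $\Phi(b_k)=b_k^N$ form a regular sequence on it. So do the $b_k$. Therefore $\cR^A$ is maximal Cohen-Macaulay over the regular ring $\cR^1[z^{-1}]$, hence locally free. Since $\cM^A/(b_1^N,\dots,b_s^N)$ is filtered by $N^s$ copies of $\cR^A$, its rank is $N^{3n+s}$. The grading splits it into $|L/NL|=N^s$ isomorphic summands, one of which is induced from $\cA(U_z)$.
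\end{proof}

\subsection{Skeins with one free endpoint}
\label{sect:Free}

Fix $v\in S$. Consider the skein module defined like $\cM^A$, using tangles that have one more endpoint at $(v,1)$. It is a right $\cM^A$--module by stacking underneath. Divide it by the $b_k$ and localize as above. This gives right $\cA$--modules $\cV_\mu$, indexed by the $\mu\in\Z^s$ with $\sum\mu_k$ odd. Moving $v$ along a path does not change them up to isomorphism.

Stacking a tangle on top gives homomorphisms of right modules. In particular, a simple path $\alpha$ from $v$ to $x_k$ defines
$$
\iota_\alpha\colon\cA_{\mu-e_k}\to\cV_\mu\qquad\text{and}\qquad\delta_\alpha\colon\cV_\mu\to\cA_{\mu+e_k}.
$$
The first adds a strand from the marking to $v$ along $\alpha$. The second drags the free endpoint to the marking along $\alpha$. Their framings are fixed arbitrarily.

Also, the algebra $\cH$ of skeins in $S\times[0,1]$ with two endpoints $(v,0)$ and $(v,1)$ acts on $\cV_\mu$. In the Appendix, we associate an invertible element $W_\gamma\in\cH$ to each simple loop $\gamma$ based at $v$. The closed curves obtained by pushing $\gamma$ off $v$ to its left and to its right are respectively
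\begin{equation}
\label{eq:PushOff}
-(W_\gamma+W_\gamma^{-1})\qquad\text{and}\qquad-(q^{-1}W_\gamma+qW_\gamma^{-1}).
\end{equation}

Given $k$, place $v$ in a collar of the $k$--th boundary circle. Let $\alpha$ be the short path from $v$ to $x_k$, and write $\iota=\iota_\alpha$ and $\delta=\delta_\alpha$. Let $W_k$ be the element $W_\gamma$ for the loop that runs along the collar, with the boundary on its left.

\begin{lem}
\label{lem:Exact}
The following sequence is exact and locally split:
\begin{equation}
\label{eq:Exact}
0\to\cA_{\mu-e_k}\xrightarrow{\ \iota\ }\cV_\mu\xrightarrow{\ \delta\ }\cA_{\mu+e_k}\to0.
\end{equation}
\end{lem}

\begin{proof}
On $U_z$, some simple arc $c$ with an end at $x_k$ is invertible. Arrange that $v$ cuts it into $\alpha$ and another path $\beta$. The compositions $\delta\iota$ and $\delta_\beta\iota_\beta$ vanish, since they create a trivial arc. The compositions $\delta_\beta\iota$ and $\delta\iota_\beta$ are non-zero multiples of the left multiplication by $c$. Thus $(\iota,\iota_\beta)$ is injective.

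Now push $c$ off $v$, and let $L_c$ be the operator that stacks it on top of $\bigoplus\cV_\mu$. By transparency, $L_c^N$ is the right multiplication by $\Phi(c)$, so $L_c$ is invertible on $U_z$. Seen from the side, $c$ crosses the vertical strand at $v$ once. The Kauffman relation gives $L_c=\kappa\,\iota\delta_\beta+\kappa'\iota_\beta\delta$ with constants $\kappa,\kappa'$. So $(\iota,\iota_\beta)$ is also surjective, and the lemma follows.
\end{proof}

\subsection{Eigenvalues at the punctures}

\begin{prop}
\label{prop:Eigenvalues}
The sheaf $\cA$ is a locally free $\cO_Y$--algebra of rank $N^{d}$, in which $[P_k]=-(h_k+h_k^{-1})$. For a suitable orientation of the loops $P_k$, the following hold.
\begin{enumerate}
\item Every section $a$ of $\cA_\mu$ satisfies $h_ka=q^{\mu_k}ah_k$.
\item The operator $W_k$ preserves the sequence \eqref{eq:Exact}. It acts by right multiplication by $q^{\mu_k}h_k$ on the first term, and by $q^{-\mu_k}h_k^{-1}$ on the last term.
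\item The closed curve $P_k$ acts on $\cV_\mu$ by right multiplication by $-(q^{\mu_k}h_k+q^{-\mu_k}h_k^{-1})$.
\end{enumerate}
\end{prop}

Reversing $P_k$ only replaces the coordinate $h_k$ by $h_k^{-1}$, which does not affect our theorems.

\begin{proof}
The compositions $\delta W_k^{\pm1}\iota$ create the arc $b_k$, and hence vanish. So $W_k$ preserves \eqref{eq:Exact}, and there are invertible sections $u,u'$ of $\cA$, acting by left multiplication, with
$$
W_k\iota=q\,\iota u\qquad\text{and}\qquad\delta W_k=q\,u'\delta.
$$
The right push-off $P'$ of our loop is disjoint from $\alpha$. Thus $P'\iota=\iota[P_k]$ and $\delta P'=[P_k]\delta$. By \eqref{eq:PushOff},
$$
u+u^{-1}=u'+u'^{-1}=-[P_k].
$$
Every link can be pushed out of the collar, so $u$ and $u'$ commute with $\SSS$.

Let $K=\C(Y')$. The field $\C(Y)$ has degree $N^s$ over $K$, and is generated by the $h_k+h_k^{-1}$. By Theorem~\ref{thm:Known}, $\SSS\otimes_{\C[X]}K$ is therefore a simple algebra with center $\C(Y)$, where $[P_k]=-(h_k+h_k^{-1})$. Its dimension over $K$ is $N^{3n}$. By Lemma~\ref{lem:LocallyFree}, it maps isomorphically to the generic fiber of $\cA$. It follows that $u$ and $u'$ are central and belong to $\{h_k,h_k^{-1}\}$. Orient $P_k$ so that $u=h_k$. Then $\cA$ is an $\cO_Y$--algebra. It is locally free of rank $N^{3n-s}$, since $Y$ is irreducible and \'etale over $Y'$.

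Let $c$ be a generically invertible simple arc. Conjugation by $c$ fixes $K$, so that $h_kc=\omega\,ch_k$ for some root of unity $\omega$. If $c$ has no end at $x_k$, it commutes with $[P_k]$ and $\omega=1$. Otherwise, cut it into $\alpha$ and $\beta$ as in Lemma~\ref{lem:Exact}.

The tangles $\delta W_k\iota_\beta$ and $\delta_\beta W_k^{-1}\iota$ have the same projection, namely $c$ with its end $\alpha$ wound once around the boundary. This projection has at most one crossing, and one smoothing of that crossing contains $b_k$. The two tangles are therefore proportional in $\cR^A$. So $u'c$ is a constant multiple of $cu^{-1}$, which proves that $u'=h_k^{-1}$.

Let $P=-(W_k+W_k^{-1})$ be the left push-off, and normalize $c$ as $\delta_\beta\iota$. Then
$$
\delta_\beta P\iota=-c\,(qh_k+q^{-1}h_k^{-1}).
$$
If $\beta$ ends on another marking, the left hand side is $[P_k]c$, and $\omega=q$. If $\beta$ ends at $x_k$, slide $v$ along $c$ to the other end. The formula for $\delta W_k$ then shows that the left hand side is $-(qh_k^{-1}+q^{-1}h_k)c$, and $\omega=q^2$. This proves (1), since the degrees of the factors of $z$ generate $L$.

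Part (2) follows from (1) and from the values of $u$ and $u'$. The two eigenvalues in (2) are inverse to each other and generically distinct. This gives (3) generically, and then everywhere because $\cV_\mu$ is locally free.
\end{proof}

Let $\cA_h$ be the restriction of $\cA$ to $Y_h$. (The index $h$ will always refer to a point of $T$, and the index $\mu$ to a degree.) By Part~(1), tensoring with $\cA_\mu$ is an equivalence from $\cA_h$--modules to $\cA_{q^\mu h}$--modules, where $q^\mu h=(q^{\mu_k}h_k)_k$.

\subsection{Proof of Theorem~\ref{thm:Azumaya}}

Set $\St=\SSS\otimes_{\C[P_1,\dots,P_s]}\C[T]$. By Theorem~\ref{thm:Known}, $\St$ defines an Azumaya algebra of rank $N^d$ on $Y^\circ$. Its homomorphism to $\cA$, which is locally free of the same rank, must be an isomorphism on $Y^\circ$.

The homomorphism $\cA\otimes\cA^{\mathrm{op}}\to\mathcal End_{\cO_Y}(\cA)$ is a map between vector bundles of equal rank. Its determinant does not vanish on $Y^\circ$, whose complement has codimension at least $2$. So it vanishes nowhere, and $\cA$ is Azumaya.

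We next show that the cone $C$ of $\St\to\mathrm R\pi_*\cA$ is zero. It is a bounded coherent complex on $X$, and it vanishes on $X^\circ$. Suppose that $x$ is a generic point of its support, and let $e$ and $f$ be as in Proposition~\ref{prop:Small}. After localizing at $x$, the cohomology of $C$ has finite length and lies in degrees at most $f$. In particular $H^i(C)$ is equal to the local cohomology $H^i_x(C)$, which fits in the exact sequence
$$
H^i_{\pi^{-1}(x)}(\cA)\to H^i_x(C)\to H^{i+1}_x(\St).
$$
The first group is zero for $i<e-f$, because $\cA$ is a vector bundle on a smooth variety and $\pi^{-1}(x)$ has codimension at least $e-f$. The last group is zero for $i+1<e$, by Proposition~\ref{prop:CM} and because $\St$ is free over $\SSS$. Since $e\geq\max(2f+1,3)$, both vanish for all $i\leq f$. Thus $C$ vanishes at $x$, a contradiction.

We have proved that $\RG(Y,\cA)=\St$. The basis of simple diagrams shows that $\St$ is free over $\C[T]$, and $Y\to T$ is smooth. Base change to $h$ gives $\RG(Y_h,\cA_h)=\Sh$. \qed

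\section{The derived equivalence}

Let $F$ be a complex of quasicoherent $\cA_h$--modules, possibly unbounded. Write $H^i_\mu(F)$ for the $i$--th hypercohomology of $\cA_\mu\otimes_{\cA}F$, and abbreviate $H^i_{2je_1}(F)$ as $H^i_{(j)}$. We denote by $h^\epsilon$ any monomial $h_1h_2^{\pm1}\cdots h_s^{\pm1}$.

\begin{lem}
\label{lem:Step}
$ $
\begin{enumerate}
\item If $H^*_{(j)}=0$ and $H^*_{(j+1)}\neq0$, then $q^{2j}h_1=\pm1$, or $q^{2j+2}h^\epsilon=q^n$ for some $\epsilon$.
\item If $H^*_{(j)}=0$ and $H^*_{(j-1)}\neq0$, then $q^{2j}h_1=\pm1$, or $q^{2j-2}h^\epsilon=q^{-n}$ for some $\epsilon$.
\end{enumerate}
When $h_1$ is not a root of unity, both statements also hold with $H^*$ replaced by a single $H^i$.
\end{lem}

\begin{proof}
For (1), use \eqref{eq:Exact} with $k=1$ and $\mu=(2j+1)e_1$. The cohomology $M$ of $\cV_\mu\otimes F$ is an $\cH$--module, and it is isomorphic to $H^*_{(j+1)}$. By Proposition~\ref{prop:Eigenvalues}, $W_1$ acts on $M$ by the scalar $q^{-2j-1}h_1^{-1}$, and $P_k$ acts by $-(h_k+h_k^{-1})$ for $k\geq2$. The conclusion is given by Theorem~\ref{thm:Scalar} in the Appendix. For (2) take $\mu=(2j-1)e_1$, so that $W_1$ acts by $q^{2j-1}h_1$.

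If $h_1$ is not a root of unity, the eigenspaces of $W_1$ split \eqref{eq:Exact}, and the argument applies in each degree.
\end{proof}

\begin{lem}
\label{lem:Koszul}
If $H^*_{(j)}=0$ for $n+1$ consecutive values of $j$, then $H^*_{(j)}=0$ for every $j$.
\end{lem}

\begin{proof}
The disjoint arcs $c_0,\dots,c_n$ commute up to powers of $A$. Their left multiplications, with signs modified by these powers, therefore define a Koszul complex of right $\cA$--modules
$$
0\to\cA_{2je_1}\to\cA_{2(j+1)e_1}^{\oplus(n+1)}\to\dots\to\cA_{2(j+n)e_1}^{\oplus(n+1)}\to\cA_{2(j+n+1)e_1}\to0.
$$
Near each point some $c_i$ is invertible, and the complex is the cone of an isomorphism. So it is exact, and remains so after tensoring with $F$. The vanishing thus extends by one step in each direction.
\end{proof}

\begin{prop}
\label{prop:Generator}
If $N\geq n$ and $h$ is regular, then $\RG(F)=0$ implies that $F=0$.
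\end{prop}

\begin{proof}
Let $[a,b]$ be the largest interval containing $0$ on which $H^*_{(j)}=0$. By Lemma~\ref{lem:Koszul}, it is either all of $\Z$ or finite with $b-a<n$. Suppose the latter.

By Lemma~\ref{lem:Step} and regularity, either $q^{2b}h_1=\pm1$ and $b\geq1$, or $b\geq n-1$. In the same way, either $q^{2a}h_1=\pm1$ and $a\leq-1$, or $a\leq1-n$. If the first alternative holds at both ends, then $N$ divides $b-a$. In all cases $b-a\geq n$, a contradiction. Thus $H^*_\mu(F)=0$ for every $\mu\in2\Z e_1$.

Suppose inductively that $H^*_\mu(F)=0$ for every $\mu\in L$ supported on the first $k-1$ coordinates, with $k\geq2$. Let $\nu\notin L$ be supported on these coordinates. The sequence \eqref{eq:Exact} for the first puncture shows that $\cV_\nu\otimes F$ has no cohomology. The sequence for the $k$--th puncture then gives isomorphisms
$$
H^i_{\nu+e_k}(F)\cong H^{i+1}_{\nu-e_k}(F)
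$$
that commute with $W_k$. But $W_k$ acts by $h_k^{-1}$ on one side and by $h_k$ on the other, and $h_k\neq\pm1$. Both sides are consequently zero.

Among the $\mu$ supported on the first $k$ coordinates, we now have vanishing for $\mu_k=-1,0,1$. Suppose that it holds for $\mu_k=m$. The sequence for the first puncture shows that $\cV_\nu\otimes F$ has no cohomology when $\nu_k=m$. The sequence for the $k$--th puncture shows that vanishing for $\mu_k=m-1$ is equivalent to vanishing for $\mu_k=m+1$. This completes the induction.

In particular $F\otimes\cO(m\theta)=\cA_{Nm\theta}\otimes F$ has no cohomology for any $m$. Since $\cO(\theta)$ is ample, $F=0$.
\end{proof}

\begin{proof}[Proof of the first half of Theorem~\ref{thm:Localization}]
By Theorem~\ref{thm:Azumaya} and Proposition~\ref{prop:Generator}, $\cA_h$ is a compact generator of the derived category of quasicoherent $\cA_h$--modules, with no higher self-extensions. So $\RG$ is an equivalence with the derived category of all $\Sh$--modules. Because $Y_h$ is smooth and projective over an affine variety, and $\cA_h$ is Azumaya, standard tilting theory shows that it restricts to an equivalence of the bounded coherent categories, and that $\Sh$ has finite global dimension (see \cite{HV}).
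\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Consequences}]
The algebra $\Sh$ is Cohen-Macaulay, as the quotient of $\SSS$ by a regular sequence. It is Azumaya in codimension $1$ by Theorem~\ref{thm:Known} and Lemma~\ref{lem:Strata}. Among the $N^s$ points $h$ with given $h_k^N$, at most $\bigl(s+2^{s-1}(n-1)\bigr)N^{s-1}$ fail to be regular. This proves (1).

For (2), write $h'=q^\mu h$ with $\mu\in L$, which is possible since $N$ is odd, and tensor with $\cA_\mu$. For (3), note that $E_y$ is the image under $\RG$ of the simple $\cA_h$--module at $y$. Part (4) holds because $\RG$ is linear over $\C[X]$, and hence respects supports.
\end{proof}

\section{Puncture invariants that are not regular}

We now prove the second half of Theorem~\ref{thm:Localization}, so that $s\geq2$ and $N\geq n$. Bezrukavnikov and Kaledin \cite[Prop.~2.2]{BK} prove the following. For an Azumaya algebra without higher cohomology on a smooth connected variety, projective over an affine one and with trivial canonical bundle, $\RG$ is an equivalence as soon as the algebra of sections has finite global dimension. This applies to $\cA_h$, since $Y_h$ is symplectic. It is therefore enough to show that $\RG$ is not an equivalence.

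Call a point $(r,h)$ of $\widetilde X=X\times_{\C^s}T$ \emph{bad} if, after localizing $Y_h$ at the point $r\in X$, some non-zero complex of $\cA_h$--modules has no cohomology. We need a bad point above each $h$ that is not regular.

\begin{lem}
\label{lem:Specialize}
If the very general points of an irreducible closed subvariety of $\widetilde X$ are bad, so are all its points.
\end{lem}

\begin{proof}
Let $G_m=\cA\otimes\cO(m\theta)$, and let $C_m$ be the cone of $\cA\otimes^{\mathrm L}_{\St}\RG(G_m)\to G_m$ on $Y$. This complex is bounded above with coherent cohomology sheaves, and $\RG(C_m)=0$. Its formation commutes with localization and with restriction to $Y_h$. As the $G_m$ generate the derived category, a point is bad exactly when some $C_m$ remains non-zero after these two operations. By Nakayama's lemma, the bad points are then the images of the supports of the cohomology sheaves of the $C_m$. They form a countable union of closed sets, since $Y\to\widetilde X$ is proper.
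\end{proof}

\begin{lem}
If $h_k=\pm1$, there is a bad point above $h$.
\end{lem}

\begin{proof}
Fix $h_k$. The points $(r,h)$ where $r$ comes from a homomorphism with $r(P_k)=h_k\mathrm{Id}$ form an irreducible closed subvariety, in which the other $h_j$ take all values. By Lemma~\ref{lem:Specialize}, we can take $(r,h)$ general in this subvariety. Then $r$ is irreducible, $h_j^N\neq\pm1$ for $j\neq k$, and $\pi^{-1}(r)=\PP^1$.

The derivative of $T_N$ is non-zero at each $h_j+h_j^{-1}$, including for $j=k$. The center of $\SSS$ is therefore \'etale over $X$, and smooth, at the corresponding point. By Proposition~\ref{prop:CM}, $\SSS$ is locally free there. It is Azumaya outside of codimension $2$, hence Azumaya at this point. Its pull-back then maps isomorphically to $\cA_h$ near $\PP^1$. So $\cA_h|_{\PP^1}$ is a trivial vector bundle, and the module $\cA_h|_{\PP^1}\otimes\cO_{\PP^1}(-1)$ has no cohomology.
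\end{proof}

\begin{lem}
If $h^\epsilon=q^{n-2j}$ with $1\leq j\leq n-1$, there is a bad point above $h$.
\end{lem}

\begin{proof}
Write $\epsilon=(1,\epsilon_2,\dots,\epsilon_s)$. Let $r(h)$ be the diagonal character with eigenvalue $h_k^{N\epsilon_k}$ on $P_k$ and $1$ on the standard generators of the handles. By Lemma~\ref{lem:Specialize}, it suffices to show that $(r(h),h)$ is bad for $h$ very general on our hypersurface. As $s\geq2$, no $h_k$ is then a root of unity, and neither is $h^{\epsilon'}$ for $\epsilon'\neq\epsilon$. We work over the local ring of $X$ at $r(h)$.

Begin with $j=1$. The proof of Lemma~\ref{lem:Strata} shows that $\pi^{-1}(r(h))$ is the projective space $\PP^{n-1}$ of non-split extensions. The $c_i$ are the values of the extension cocycle, so $\cO(2e_1)$ is ample on it. Let $F$ be the restriction of $\cA_h$ to a line in this fiber. Then $H^0_{(m)}$ is zero for $m\ll0$ and non-zero for $m\gg0$. By Lemma~\ref{lem:Step}(1), if $H^0_{(m)}=0\neq H^0_{(m+1)}$ then $N$ divides $m$. After twisting $F$ by a power of $\cO(2e_1)$, we can assume that
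$$
H^0_{(0)}=0\qquad\text{and}\qquad H^0_{(1)}\neq0.
$$

Let $h'=q^{2e_1}h$, and consider the $\cA_h$--module $B=\cA_{-2e_1}\otimes\cA_{h'}$. The sheaf $\cA_{h'}$ has no higher cohomology. By Lemma~\ref{lem:Step}(2) neither has $B$, because $q^{n-2}\neq q^{-n}$ when $N\geq n\geq2$. If our point were not bad, $\RG$ would be an equivalence, and
$$
\RG(\cA_{2e_1}\otimes F)=\mathrm{RHom}_{\cA_h}(B,F)=\mathrm{RHom}_{\Sh}\bigl(\Gamma(B),\RG(F)\bigr).
$$
But $\RG(F)$ lies in degrees at least $1$, and therefore so does the right hand side. This contradicts $H^0_{(1)}\neq0$.

So there is a complex $F'\neq0$ with $H^*_{(0)}=0$. Since $N$ divides none of $1,\dots,n-2$, Lemma~\ref{lem:Step}(2) shows that $H^*_{(1-j)}=0$ for $1\leq j\leq n-1$. The complex $\cA_{2(1-j)e_1}\otimes F'$ provides the required bad point on the hypersurface $h^\epsilon=q^{n-2j}$.
\end{proof}

The set $\{q^{n-2j};\ 1\leq j\leq n-1\}$ is invariant under inversion, so these two lemmas cover every $h$ that is not regular. This completes the proof of Theorem~\ref{thm:Localization}. \qed

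\section{The case where $A^N=-1$}
\label{sect:Minus}

If $A^N=-1$, then $(-A)^N=+1$. A spin structure defines Barrett's isomorphism $\SSS\cong\mathcal S^{-A}(S)$ \cite{Ba}, which is compatible with the Chebyshev homomorphisms. When the spin structure extends over the punctures, this isomorphism fixes each $[P_k]$. It therefore identifies the algebras $\Sh$ for $A$ and for $-A$. Since $q$ is unchanged, all our results carry over.

\section*{Appendix. Tangles with one vertical strand}

Here $A$ is any non-zero number and $q=A^2$. Recall that $\cH$ is the algebra of skeins in $S\times[0,1]$ with endpoints $(v,0)$ and $(v,1)$.

A loop in the unit tangent bundle of $S$ defines a framed braid with one strand, and hence an invertible element of $\cH$. The fiber of the bundle gives the scalar $-A^{\pm3}$. For a smooth simple loop $\gamma$ based at $v$, let $\widehat\gamma\in\cH$ correspond to its tangent lift. This does not depend on the direction of $\gamma$ at $v$, because the fiber is central.

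Seen from the side, a push-off of $\gamma$ crosses the vertical strand once. By the Kauffman relation, the two push-offs are $A\widehat\gamma+A^{-1}\widehat\gamma^{-1}$ and $A^{-1}\widehat\gamma+A\widehat\gamma^{-1}$. We name the sides of oriented curves so that the first one is on the left, and set $W_\gamma=-A\widehat\gamma$. This gives \eqref{eq:PushOff}. We will need three more rules.

\begin{enumerate}
\item[(a)] If $\gamma$ bounds a disk on its left, its left push-off is a trivial knot, so that $\widehat\gamma=-A^{-3}$ and $W_\gamma=q^{-1}$. If it bounds a disk on its right, then $W_\gamma=q^2$.

\item[(b)] Suppose that $\gamma$ and $\gamma'$ meet only at $v$, where their left sides are disjoint sectors. Then $\gamma\gamma'$ is represented by a simple loop, and $W_{\gamma\gamma'}=qW_\gamma W_{\gamma'}$. Indeed the factor depends only on a neighborhood of $v$, and can be read from (a) when both loops bound disks.

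\item[(c)] Suppose that $\alpha$ and $\beta$ meet only at $v$, transversely. For one orientation of $\beta$, the simple loop $\alpha'=\beta\alpha^{-1}\beta^{-1}$ has the same left push-off as $\alpha$. The two loops are the ends of an annulus, and their tangent lifts give $W_{\alpha'}=q\,\widehat\beta\,W_\alpha^{-1}\widehat\beta^{-1}$.
\end{enumerate}

\begin{thm}
\label{thm:Scalar}
Let $M$ be a non-zero $\cH$--module on which $W_1$ acts by a scalar $\eta_1$, and on which $P_k$ acts by $-(\eta_k+\eta_k^{-1})$ for $k\geq2$. Then either $\eta_1=\pm q^{-1}$, or
$$
\eta_1\eta_2^{\pm1}\cdots\eta_s^{\pm1}=q^{1-n}
$$
for some choice of signs.
\end{thm}

\begin{proof}
Set $x=q\eta_1$ and assume that $x^2\neq1$. All conjugates of $W_1$ act on $M$ by $\eta_1$. By (b), sliding a simple loop $\gamma$ across the first puncture therefore multiplies the action of $W_\gamma$ by $x^{\pm1}$. We will use this to separate the terms $W_\gamma$ and $W_\gamma^{-1}$ in relations coming from \eqref{eq:PushOff}.

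Choose a standard system of loops $\xi_1,\dots,\xi_s,\alpha_1,\alpha_1',\dots,\alpha_g,\alpha_g'$, meeting only at $v$ and occupying consecutive sectors. Here $\xi_k$ has the $k$--th puncture on its left, each pair $\alpha_i,\alpha_i'$ is as in (c), and the product of all these loops bounds a disk on its right. There are $n+2$ loops, so (a) and (b) give
\begin{equation}
\label{eq:Global}
W_{\xi_1}\cdots W_{\xi_s}\,W_{\alpha_1}W_{\alpha_1'}\cdots W_{\alpha_g}W_{\alpha_g'}=q^{1-n}.
\end{equation}

Consider one pair $\alpha,\alpha'$, with its loop $\beta$. Equality of the left push-offs means that
$$
W_\alpha+W_\alpha^{-1}=W_{\alpha'}+W_{\alpha'}^{-1}.
$$
Slide $\alpha$ across the first puncture along a path that avoids $\alpha\cup\beta$. On $M$, this multiplies $W_\alpha$ by $y=x^{\pm1}$, and multiplies $W_{\alpha'}$ by $y^{-1}$ because of (c). Hence
$$
yW_\alpha+y^{-1}W_\alpha^{-1}=y^{-1}W_{\alpha'}+yW_{\alpha'}^{-1}.
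$$
Since $y^2\neq1$, these two relations imply that $W_\alpha=W_{\alpha'}^{-1}$ on $M$. The handles therefore disappear from \eqref{eq:Global}.

Now let $V_j=W_{\xi_2\cdots\xi_j}$ for $2\leq j\leq s$. The right push-offs of $\xi_2\cdots\xi_j$ and of $\xi_1\xi_2\cdots\xi_j$ can both be drawn disjoint from $\xi_j$. So $W_{\xi_j}$ commutes on $M$ with both
$$
q^{-1}V_j+qV_j^{-1}\qquad\text{and}\qquad q^{-1}xV_j+qx^{-1}V_j^{-1}.
$$
It consequently commutes with $V_j$, and with $W_{\xi_2}\cdots W_{\xi_{j-1}}$ by (b). The left push-off of $\xi_j$ is $P_j$, so that $(W_{\xi_j}-\eta_j)(W_{\xi_j}-\eta_j^{-1})=0$ on $M$. By induction on $j$, the product $W_{\xi_2}\cdots W_{\xi_s}$ is annihilated by a polynomial whose roots are of the form $\eta_2^{\pm1}\cdots\eta_s^{\pm1}$. By \eqref{eq:Global} this product is the scalar $q^{1-n}\eta_1^{-1}$, which concludes the proof.
\end{proof}

\end{document}
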